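\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\T{\mathbb T}
\def\X{\mathcal X}\def\HH{\mathcal H}\def\RR{\mathcal R}\def\MM{\mathfrak M}\def\LL{\mathbb L}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial ergodic averages with repeated degrees]{Pointwise convergence of some polynomial ergodic averages with repeated degrees}
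\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove cases of the Furstenberg--Bergelson--Leibman conjecture in which the polynomials may have equal degrees. In every measure preserving system, the averages $\frac1N\sum_{n\le N}f(T^{P(n)}x)g(T^{Q(n)}x)$ converge almost everywhere whenever $P$ and $Q$ have the same leading term. For Gaussian systems we prove the whole conjecture, for any nilpotent group, any polynomials and any number of functions. For infinitely divisible systems we prove it for all monic polynomials. As a consequence, the conjectures of Frantzikinakis--Host and Huang--Shao--Xiao on non-commuting transformations hold when the transformation carrying the nonlinear iterate is infinitely divisible. These conjectures are not settled here for arbitrary systems.
\end{abstract}

\maketitle

\section{Introduction}

By a \textbf{system} $(X,\X,\mu,T)$ we mean an invertible measure preserving transformation of a Lebesgue probability space. A \textbf{flow} is a jointly measurable, measure preserving action of some $\R^D$ on such a space. We put $[N]=\{1,\ldots,N\}$ and write $\E_{n\in A}$ for the mean over a finite set $A$.

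\subsection{Furstenberg--Bergelson--Leibman conjecture}

Suppose that $T_1,\ldots,T_d$ generate a nilpotent group, and let $\gamma_j(n)=T_1^{P_{1,j}(n)}\cdots T_d^{P_{d,j}(n)}$ with $P_{i,j}\in\Z[n]$. The conjecture \cite{BL} predicts that for $f_1,\ldots,f_k\in L^\infty(\mu)$ the averages
\begin{equation}\label{FBL}
\E_{n\in[N]}\prod_{j=1}^k f_j(\gamma_j(n)x)
\end{equation}
converge in norm and almost everywhere. Norm convergence is a theorem of Walsh \cite{W}.

For one function the pointwise problem is now solved. The commuting case goes back to Bourgain \cite{B89}, and step two is due to Ionescu, Magyar, Mirek and Szarek \cite{IMMS}. Song \cite{S} treated arbitrary step; see also the announcement \cite{I}. For commuting transformations, averages over rectangles in several variables were treated in \cite{HKLMSW}.

For several functions and linear iterates there is Bourgain's double recurrence theorem \cite{B90}. The preprint \cite{O} and its companions give three linear iterates of any transformation, and any number of them for a mixing transformation. For nonlinear iterates, Krause, Mirek and Tao \cite{KMT} handled the pair $(n,P(n))$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} then handled $\gamma_j(n)=T_j^{P_j(n)}$ with commuting $T_j$ and polynomials of \emph{distinct degrees}. Arbitrary polynomials can be allowed in $K$-systems \cite{DL,X}, and arbitrarily many linear iterates in distal systems \cite{HSY,DS}.

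\subsection{Continuous-time analogues}

For flows, Kosz, Langowski, Mirek and Plewa \cite{KLMP} proved that polynomial averages of one function over rectangles converge almost everywhere. Huang, Shao and Xiao \cite[Question 1.1]{HSX} asked whether this remains true for several functions, and they settled some special cases. One of these is the average of $f(T^tx)g(T^tS^{Q(t)}x)$ for commuting flows and $\deg Q\ge2$.

\subsection{Ergodic theorems without commutativity}

Let $T$ have zero entropy, let $S$ be any transformation of the same space, and let $\deg P\ge2$. Frantzikinakis and Host \cite{FH} proved that the averages of $f(T^nx)g(S^{P(n)}x)$ converge in norm, and they expected almost everywhere convergence. Huang, Shao and Xiao \cite{HSX} conjectured, more generally, that
\begin{equation}\label{HSXconj}
\lim_{N\to\infty}\E_{n\in[N]}f_1(T^{a_1n}x)f_2(T^{a_2n}x)g(S^{P(n)}x)
\end{equation}
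exists almost everywhere, and they proved the analogue for flows. They also asked \cite[Question 5.1]{HSX} about two non-commuting flows, each carrying several polynomials, when all the degrees for one flow exceed all the degrees for the other.

\subsection{Main results}

The first result places no condition on the system.

\begin{thmA}
Let $T,S$ be commuting invertible measure preserving transformations of $(X,\X,\mu)$. Let $P_1,P_2\in\Z[n]$ be non-constant and of different degrees. Then for all $f,g\in L^\infty(\mu)$ the limit
\begin{equation}\label{TA}
\lim_{N\to\infty}\E_{n\in[N]}f(T^{P_1(n)}x)\,g(T^{P_1(n)}S^{P_2(n)}x)
\end{equation}
exists for $\mu$-a.e.\ $x$. In particular, $\E_{n\in[N]}f(T^{P(n)}x)g(T^{Q(n)}x)$ converges almost everywhere whenever $P,Q\in\Z[n]$ have the same leading term.
\end{thmA}

This covers the pairs $(n^2,n^2+n)$ and $(P(n),P(n+h))$. The choice $P_1(n)=n$ gives the discrete version of the result of \cite{HSX} quoted in Subsection 1.2.

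Next we turn to Gaussian systems, which are defined in Subsection \ref{GP}.

\begin{thmB}
Let $(X,\X,\mu,\HH)$ be a Gaussian space and let $f_1,\ldots,f_k\in L^\infty(\mu)$.
\begin{enumerate}
\item If $T_1,\ldots,T_d$ are Gaussian transformations generating a nilpotent group, then the averages \eqref{FBL} converge almost everywhere for all $P_{i,j}\in\Z[n]$.
\item If moreover $T_1,\ldots,T_d$ commute, the same holds for $P_{i,j}\in\Z[n_1,\ldots,n_r]$ and averages over $[N_1]\times\cdots\times[N_r]$, as $\min_iN_i\to\infty$.
\item If $(T^{\bf t})_{{\bf t}\in\R^D}$ is a Gaussian flow and ${\bf P}_j:\R^r\to\R^D$ are polynomial maps, then the averages of $\prod_jf_j(T^{{\bf P}_j({\bf t})}x)$ over $\prod_i[0,M_i]$ converge almost everywhere as $\min_iM_i\to\infty$.
\end{enumerate}
\end{thmB}

Thus the Furstenberg--Bergelson--Leibman conjecture is true, and \cite[Question 1.1]{HSX} has a positive answer, for Gaussian systems and their factors. Nothing is assumed about the spectral measure. These systems may be weakly mixing, rigid and of zero entropy, with arbitrarily slow decay of averaged correlations.

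We call a system \textbf{infinitely divisible} if it is a factor of the product of a weakly mixing Gaussian system and a weakly mixing Poisson suspension. Every ergodic stationary infinitely divisible process generates such a system \cite{Ma,Roy}.

\begin{thmC}
Let $(X,\X,\mu,T)$ be infinitely divisible. Let $P_1,\ldots,P_k\in\Z[n]$, and assume that any two of them which have the same degree $\ge2$ also have the same leading coefficient. Then $\E_{n\in[N]}\prod_jf_j(T^{P_j(n)}x)$ converges almost everywhere for all $f_1,\ldots,f_k\in L^\infty(\mu)$.
\end{thmC}

The hypothesis holds for all monic families, and also for $(n,2n,\ldots,kn,n^2)$. It allows arbitrary linear relations among the polynomials.

\begin{thmD}
Let $T,S$ be invertible measure preserving transformations of $(X,\X,\mu)$, not assumed to commute. Suppose that $T$ has zero entropy and $S$ is infinitely divisible. Let $P\in\Z[n]$ with $\deg P\ge2$, let $a_1,\ldots,a_l\in\Z$, and let $f_1,\ldots,f_l,g\in L^\infty(\mu)$. Then for $\mu$-a.e.\ $x$,
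\[
\lim_{N\to\infty}\E_{n\in[N]}\Big(g(S^{P(n)}x)-\int g\,d\mu\Big)\prod_{i=1}^lf_i(T^{a_in}x)=0 .
\]
In particular, the limit \eqref{HSXconj} exists almost everywhere.
\end{thmD}

\begin{corE}
Let $(S^t)_{t\in\R}$ be a weakly mixing Gaussian flow, and let $(T^t)_{t\in\R}$ be any flow on the same space. Let $P_i,Q_j\in\R[t]$ be finitely many polynomials such that $\deg P_i<\deg Q_j$ for all $i,j$, and such that all $Q_j$ and all $Q_j-Q_{j'}$ with $j\ne j'$ are non-constant. Then for bounded $f_i,g_j$ and $\mu$-a.e.\ $x$,
\[
\lim_{M\to\infty}\frac1M\int_0^M\Big(\prod_jg_j(S^{Q_j(t)}x)-\prod_j\int g_j\,d\mu\Big)\prod_if_i(T^{P_i(t)}x)\,dt=0 .
\]
\end{corE}

Together with Theorem B(3), this answers \cite[Question 5.1]{HSX} for such $S$ when $T$ is also Gaussian. The two Gaussian structures need not be related.

\begin{rem}
These results fall short of the general conjectures. Only Theorem A holds in all systems, and it involves two functions. Theorem D is general in $T$ but not in $S$.
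\end{rem}

\subsection{A brief overview of the proofs}

For fixed $f$, the average in \eqref{TA} is a linear operator in $g$. It is a transpose of an average with distinct degrees, so the Weyl inequality of \cite{KMPWW} controls it at each single scale. Maximal estimates, however, do not pass to transposes. We approximate the operator by a sum of products $\Phi_NK\Psi_N$, where $\Phi_N,\Psi_N$ are Fourier multipliers and $K$ has small norm and does not depend on $N$. The division into small and large scales is Bourgain's \cite{B89}. The use of a two-parameter Rademacher--Menshov argument for small scales and of metric entropy for large scales is adapted from \cite{KMT}. Only $\ell^2$ estimates are needed.

For Theorem B we write a multiple average of Gaussian exponentials exactly as a conditional expectation of a one-function average on a larger nilpotent system. The idea comes from decoupling of Gaussian chaos \cite{Kw}. For Poisson suspensions a similar identity holds, except at those times when one particle is seen by two of the functions. This event involves only two polynomials, and Theorem A and its predecessors show that it has density zero. This gives Theorem C. Theorem D follows by disjointness, along the lines of \cite{FH}.

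\subsection*{Organization of the paper}
Section \ref{pre} collects definitions and quoted results. Theorem A is proved in Section \ref{secA}, Theorems B and C in Section \ref{secBC}, and Theorem D and Corollary E in Section \ref{secDE}. Section \ref{secQ} contains a question.

\section{Preliminaries}\label{pre}

\subsection{Notations}
\begin{itemize}
\item $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. A difference of two points of $\T$ is regarded as a number in $(-\frac12,\frac12]$.
\item $\vec e_1,\vec e_2$ is the standard basis of $\Z^2$, and $\widehat g(\xi)=\sum_xg(x)e(-x\cdot\xi)$.
\item For bounded $m:\T\to\mathbb C$ and $i=1,2$, $[m]_i$ is the operator on $\ell^2(\Z^2)$ that multiplies $\widehat g(\xi)$ by $m(\xi_i)$.
\item For a sequence $(v_j)$ in a normed space,
\[
V^\rho(v_j)=\sup_j\norm{v_j}+\sup_{j_0<\cdots<j_l}\Big(\sum_i\norm{v_{j_i}-v_{j_{i-1}}}^\rho\Big)^{1/\rho}.
\]
\item If $\pi:Y\to X$ is measure preserving, we regard $\E(F|\pi)$ as a function on $X$.
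\end{itemize}

\subsection{Gaussian systems and Poisson suspensions}\label{GP}

A \textbf{Gaussian space} is a Lebesgue space $(X,\X,\mu)$ with a closed real subspace $\HH\subset L^2(\mu)$ that consists of centered Gaussian variables and generates $\X$. A transformation $T$ is \textbf{Gaussian} if $\HH\circ T=\HH$. A flow is Gaussian if all its elements are. The functions $e^{i\xi}$, $\xi\in\HH$, span a dense subspace of $L^2(\mu)$, and $\int e^{i\xi}d\mu=e^{-\norm\xi^2/2}$.

Let $R$ be an invertible measure preserving transformation of a standard $\sigma$-finite space $(Z,m)$. Its \textbf{Poisson suspension} is the map $\omega\mapsto R_*\omega$ on counting measures $\omega$, distributed as the Poisson process of intensity $m$. We use the colouring theorem \cite{Ki}: if the points of $\omega$ receive independent uniform colours from $[k]$, then the colour classes are independent Poisson processes of intensity $m/k$.

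\subsection{Ergodic theorems}

\begin{thm}\label{linear}
Let $F$ be a bounded function on a Lebesgue probability space. The following averages converge almost everywhere.
\begin{enumerate}
\item \cite[Theorem 1.1 and \S1.2]{S} $\E_{n\in[N]}F(T_1^{P_1(n)}\cdots T_d^{P_d(n)}x)$, where $P_i\in\Z[n]$ and the $T_i$ generate a nilpotent group.
\item \cite[Theorem 1.7]{HKLMSW} The same averages over $\prod_i[N_i]$ as $\min N_i\to\infty$, where $P_i\in\Z[n_1,\ldots,n_r]$ and the $T_i$ commute.
\item \cite[Theorem 1.5]{KLMP} The averages of $F(T^{{\bf P}({\bf t})}x)$ over $\prod_i[0,M_i]$ as $\min M_i\to\infty$, for an $\R^D$-flow and a polynomial map ${\bf P}:\R^r\to\R^D$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{B90,KMPWW}]\label{double}
If $P,Q\in\Z[n]$ are both linear, or have different degrees, then $\E_{n\in[N]}f(T^{P(n)}x)g(T^{Q(n)}x)$ converges almost everywhere, in every system and for all bounded $f,g$.
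\end{thm}

\begin{thm}[\cite{Be}]\label{PET}
Let $T$ be weakly mixing, and let $P_j\in\Z[n]$ be non-constant with non-constant pairwise differences. Then $\E_{n\in[N]}\prod_jf_j\circ T^{P_j(n)}\to\prod_j\int f_j\,d\mu$ in $L^2(\mu)$ for all bounded $f_j$.
\end{thm}

\subsection{Two inequalities on $\Z^2$}

Let $P_1,P_2\in\Z[n]$ have distinct degrees $d_1,d_2\ge1$. For $s\ge1$ let $\RR_s\subset\T$ be the set of fractions with denominator at most $2^s$, and let $\RR_0=\emptyset$. The set $\RR_s$ is $4^{-s}$-separated and has at most $4^s$ elements. Define the major arcs
\[
\MM_i(N,s)=\{\xi\in\T:\dist(\xi,\RR_s)\le2^sN^{-d_i}\},\qquad \MM_i(N,0)=\emptyset .
\]
The next statement is the multilinear Weyl inequality of \cite{KMPWW} for two functions in $\ell^2$.

\begin{thm}[\cite{KMPWW}]\label{weyl}
There are $c\in(0,1)$ and $C>0$, depending only on $P_1,P_2$, with the following property. Suppose that $\widehat h(\xi)=0$ whenever $\xi_1\in\MM_1(N,s)$, or that $\widehat g(\xi)=0$ whenever $\xi_2\in\MM_2(N,s)$. Then
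\[
\norm{\E_{n\in[N]}h(\cdot-P_1(n)\vec e_1)\,g(\cdot+P_2(n)\vec e_2)}_{1}\le C(2^{-cs}+N^{-c})\norm h_2\norm g_2 .
\]
\end{thm}

\begin{thm}[\cite{B89,JKRW}]\label{var}
For $\rho>2$, $Q\in\N$ and $g\in\ell^2(\Z^2)$,
\[
\norm{V^\rho\big(\E_{n\in[M]}g(\cdot+nQ\vec e_2):M\in\N\big)}_2\le C_\rho\norm g_2 .
\]
\end{thm}

\section{Proof of Theorem A}\label{secA}

Let $b_in^{d_i}$ be the leading term of $P_i$, and let $D=\max(d_1,d_2)$. Fix $\lambda\in(1,2]$ and put $\LL=\{\lfloor\lambda^j\rfloor:j\in\N\}$. Fix $f:\Z^2\to\mathbb C$ with $|f|\le1$; we also write $f$ for multiplication by $f$. Implied constants in this section depend only on $P_1,P_2,\lambda$ and on any subscripts. Define
\[
A_Ng(x)=\E_{n\in[N]}f(x+P_1(n)\vec e_1)\,g(x+P_1(n)\vec e_1+P_2(n)\vec e_2).
\]
We have
\[
\langle A_Ng,h\rangle=\sum_yf(y)\,\E_{n\in[N]}\bar h(y-P_1(n)\vec e_1)\,g(y+P_2(n)\vec e_2).
\]
The major arcs are symmetric, so Theorem \ref{weyl} gives
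\begin{equation}\label{W}
\norm{[m_1]_1A_N}+\norm{A_N[m_2]_2}\lesssim2^{-cs}+N^{-c}
\end{equation}
whenever $|m_i|\le1$ and $m_i$ vanishes on $\MM_i(N,s)$. Norms of operators, and $O(\cdot)$ terms in operator identities, refer to $\ell^2(\Z^2)$.

\subsection{Two lemmas}

For $\alpha\in\T$ and $u\in[0,1]$ put
\[
\omega^i_{N,\alpha,u}(\xi)=e\big(b_i(Nu)^{d_i}(\xi-\alpha)\big).
\]
For rational $\alpha,\beta$ let $G(\alpha,\beta)$ be the mean value of the periodic sequence $e(\alpha P_1(n)+\beta P_2(n))$.

\begin{lemma}\label{major}
Let $\alpha,\beta\in\RR_s$ and $L\ge1$. Suppose that $|m_1|,|m_2|\le1$, that $m_1$ is supported in $|\xi-\alpha|\le LN^{-d_1}$, and that $m_2$ is supported in $|\xi-\beta|\le LN^{-d_2}$. Then
\[
[m_1]_1A_N[m_2]_2=G(\alpha,\beta)\int_0^1[m_1\omega^1_{N,\alpha,u}]_1\,f\,[m_2\omega^2_{N,\beta,u}]_2\,du+O(4^sL/N).
\]
\end{lemma}

\begin{proof}
Call the integrand $B(u)$. It has norm at most $1$ and is $O(L)$-Lipschitz in $u$. On the support of $m_1$ we have
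\[
e(\xi P_1(n))=e(\alpha P_1(n))\,\omega^1_{N,\alpha,n/N}(\xi)+O(L/N)\qquad(n\in[N]),
\]
and similarly for $m_2$. Hence the left side equals
\[
\E_{n\in[N]}e(\alpha P_1(n)+\beta P_2(n))B(n/N)+O(L/N).
\]
The exponential has a period $q\le4^s$. Split $[N]$ into intervals of length $q$ and one shorter interval. On each of them $B(n/N)$ varies by $O(qL/N)$, and the claim follows.
\end{proof}

\begin{lemma}\label{chain}
Let $\mathcal V$ be a Hilbert space of finite dimension $H^2$, let $M:\mathcal V\to L^2(\Omega)$ be linear, and let $\rho>2$. For every sequence $(v_j)$ in $\mathcal V$,
\[
\Big\|\sup_j|Mv_j|\Big\|_{L^2(\Omega)}\lesssim_\rho H^{\rho/2-1}\norm M\,V^\rho(v_j).
\]
\end{lemma}

\begin{proof}
Assume $V^\rho(v_j)=1$. Let $\m{N}_0=\{0\}$. For $l\ge1$ select the first term of the sequence, and then repeatedly the next term at distance more than $2^{-l}$ from the last one selected. This gives a $2^{-l}$-net $\m{N}_l$ of the sequence with at most $1+2^{l\rho}$ points. Each $v\in\m{N}_l$ has a neighbour $v'\in\m{N}_{l-1}$ with $\norm{v-v'}\le2^{1-l}$.

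Let $l_0\ge0$ be minimal with $2^{l_0}\ge H$, and let $(\varepsilon_a)$ be an orthonormal basis of $\mathcal V$. Pointwise on $\Omega$,
\[
\sup_j|Mv_j|\le\sum_{l=1}^{l_0}\Big(\sum_{v\in\m{N}_l}|M(v-v')|^2\Big)^{1/2}+\frac1H\Big(\sum_a|M\varepsilon_a|^2\Big)^{1/2}.
\]
The $L^2$ norm of the right side is $\lesssim\norm M\big(\sum_{l\le l_0}2^{l(\rho/2-1)}+1\big)$.
\end{proof}

\subsection{A maximal estimate}

\begin{prop}\label{max}
Let $s_0\ge1$ and let $U$ be an open neighbourhood of $\RR_{s_0}$. There is $N_0$, independent of $f$, such that
\[
\Big\|\sup_{N\in\LL,\ N\ge N_0}|A_Ng|\Big\|_2\lesssim2^{-cs_0/4}\norm g_2
\]
for every $g\in\ell^2(\Z^2)$ with $\widehat g(\xi)=0$ for $\xi_2\in U$.
\end{prop}

\begin{proof}
Fix a smooth even function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. For $s\ge1$ put $H_s=2^{15Ds}$ and $\chi_{\alpha,s}(\xi)=\chi(H_s(\xi-\alpha))$. The functions $\chi_{\alpha,s}$, $\alpha\in\RR_s$, have disjoint supports. Define
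\[
K_s=\sum_{(\alpha,\beta)\in\RR_s^2\setminus\RR_{s-1}^2}G(\alpha,\beta)\,[\chi_{\alpha,s}]_1\,f\,[\chi_{\beta,s}]_2 .
\]
Let $I(\theta)=\int_0^1e(b_1\theta u^{d_1})du$. Then
\begin{equation}\label{I}
|I(\theta)-1|\lesssim|\theta|,\qquad |I(\theta)|\lesssim|\theta|^{-1/d_1}.
\end{equation}
For $N\ge2^{20Ds}$ define
\[
\Phi_{N,s}(\xi)=\sum_{\alpha\in\RR_s}I(N^{d_1}(\xi-\alpha))\chi_{\alpha,s}(\xi),\qquad
\Psi_{N,s}(\xi)=\sum_{\beta\in\RR_s}\chi(N^{d_2}(\xi-\beta)),
\]
and
\[
L_{N,s}=[\Phi_{N,s}]_1K_s[\Psi_{N,s}]_2 .
\]
The proof has four steps.

\medskip
\noindent\textbf{Step I. The norm of $K_s$.}
We claim that
\begin{equation}\label{K}
\norm{K_s}\lesssim2^{-cs}.
\end{equation}
Apply Lemma \ref{major} with $N=2^{10s}$ and $L=1$. On the support of $\chi_{\alpha,s}$ we have $|\omega^i_{N,\alpha,u}-1|\lesssim N^D/H_s\le2^{-5s}$. Therefore
\[
[\chi_{\alpha,s}]_1A_N[\chi_{\beta,s}]_2=G(\alpha,\beta)[\chi_{\alpha,s}]_1f[\chi_{\beta,s}]_2+O(2^{-5s}).
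\]
Let $m'$ and $m''$ be the sums of $\chi_{\alpha,s}$ over $\RR_s\setminus\RR_{s-1}$ and over $\RR_{s-1}$, respectively. Summing over at most $2^{4s}$ pairs gives
\[
K_s=[m']_1A_N[m'+m'']_2+[m'']_1A_N[m']_2+O(2^{-s}).
\]
The support of $m'$ lies at distance at least $4^{-s}-2/H_s>2^{s-1}/N$ from $\RR_{s-1}$. So $m'$ vanishes on $\MM_i(N,s-1)$ for $i=1,2$, and \eqref{K} follows from \eqref{W}.

\medskip
\noindent\textbf{Step II. Reduction to the operators $L_{N,s}$.}
For large $N$ let $\sigma=\sigma(N)\ge1$ be the largest integer with $2^{20D\sigma}\le N$. In this step $c'$ denotes a small positive constant depending on $P_1,P_2$. For $1\le s\le\sigma$ put
\[
C_N=\{\xi:\dist(\xi,\RR_\sigma)\le N^{-d_2}\},\qquad
\Omega_{N,s}=\MM_2(N,s)\setminus\big(\MM_2(N,s-1)\cup C_N\big).
\]
These sets partition $\MM_2(N,\sigma)$. By \eqref{W},
\begin{equation}\label{split}
A_N=[1_{\MM_1(N,\sigma)}]_1A_N[1_{C_N}]_2+\sum_{s=1}^\sigma A_N[1_{\Omega_{N,s}}]_2+O(N^{-c'}),
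\end{equation}
and $\norm{A_N[1_{\Omega_{N,s}}]_2}\lesssim2^{-cs}$. If $\xi\in\Omega_{N,s}$, then
\[
N^{-d_2}<\dist(\xi,\RR_s)\le2^sN^{-d_2}.
\]
For fixed $\xi$ and $s$ this holds for $O(s)$ values of $N\in\LL$. By Plancherel's theorem,
\begin{equation}\label{sq1}
\sum_{N\in\LL:\ \sigma(N)\ge s}\norm{A_N[1_{\Omega_{N,s}}]_2g}_2^2\lesssim s\,4^{-cs}\norm g_2^2 .
\end{equation}

Both $\MM_1(N,\sigma)$ and $C_N$ are disjoint unions of arcs centred at the points of $\RR_\sigma$. Apply Lemma \ref{major} with $L=2^\sigma$ to each pair of arcs. The total error is $O(2^{7\sigma}/N)$. Since $2^\sigma/N\le1/H_s$ for $s\le\sigma$, the function $\chi_{\alpha,s}$ equals $1$ on the arcs centred at $\alpha$, and it vanishes on the arcs centred at the other points of $\RR_s$. So the first term of \eqref{split} equals
\begin{equation}\label{main}
\sum_{s=1}^\sigma\int_0^1[\phi_{N,s,u}]_1K_s[\psi_{N,s,u}]_2\,du+O(N^{-c'}),
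\end{equation}
where
\[
\phi_{N,s,u}=\sum_{\alpha\in\RR_s}\omega^1_{N,\alpha,u}1_{\{|\xi-\alpha|\le2^\sigma N^{-d_1}\}},\qquad
\psi_{N,s,u}=\sum_{\beta\in\RR_s}\omega^2_{N,\beta,u}1_{\{|\xi-\beta|\le N^{-d_2}\}}.
\]

Write $t=N^{d_2}\dist(\xi,\RR_s)$. Then $|\psi_{N,s,u}(\xi)-\Psi_{N,s}(\xi)|\lesssim t\,1_{\{t\le2\}}$, and this is square summable over $N\in\LL$, uniformly in $\xi$ and $u$. Let $E_{N,s}$ be the change in the $s$-th term of \eqref{main} when $\psi_{N,s,u}$ is replaced by $\Psi_{N,s}$. By \eqref{K},
\begin{equation}\label{sq2}
\sum_{N\in\LL:\ \sigma(N)\ge s}\norm{E_{N,s}g}_2^2\lesssim4^{-cs}\norm g_2^2 .
\end{equation}
Moreover, \eqref{I} gives $\big|\int_0^1\phi_{N,s,u}\,du-\Phi_{N,s}\big|\lesssim2^{-\sigma/d_1}$. Using \eqref{K} again, we arrive at
\[
A_N=\sum_{s=1}^{\sigma(N)}\big(L_{N,s}+E_{N,s}+A_N[1_{\Omega_{N,s}}]_2\big)+O(N^{-c'}).
\]

If $N\ge N_0$ and $N_0$ is large in terms of $s_0$ and $U$, then all the terms with $s\le s_0$ annihilate $g$. We may also require that $\sum_{N\in\LL,N\ge N_0}N^{-c'}\le2^{-s_0}$. In view of \eqref{sq1} and \eqref{sq2}, it remains to prove, for each $s\ge1$ and every $g\in\ell^2(\Z^2)$, that
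\begin{equation}\label{goal}
\Big\|\sup_{N\in\LL,\ N\ge2^{20Ds}}|L_{N,s}g|\Big\|_2\lesssim2^{-cs/4}\norm g_2 .
\end{equation}
From now on $s$ is fixed and is omitted from $\Phi_{N,s},\Psi_{N,s},L_{N,s},K_s,H_s$ and $\chi_{\alpha,s}$. Put $Q=(2^s)!$.

\medskip
\noindent\textbf{Step III. Proof of \eqref{goal} for $N<10Q$.}
Let $N_1<\cdots<N_J$ be the scales in question. Then $\log(J+1)\lesssim s$. Write
\[
\Phi_{N_j}=\sum_{i\le j}\delta_i,\qquad\Psi_{N_j}=\sum_{i\le j}\delta_i'.
\]
By \eqref{I} and lacunarity, $\sum_i(|\delta_i|+|\delta_i'|)\lesssim1$ everywhere on $\T$. For a dyadic interval $W\subset[J]$ let $\delta_W=\sum_{i\in W}\delta_i$, and define $\delta_W'$ in the same way. There are $O(s)$ dyadic lengths, so
\[
\sum_W\big(|\delta_W|^2+|\delta'_W|^2\big)\lesssim s .
\]
Every interval $[j]$ is a disjoint union of $O(s)$ dyadic intervals. By the Cauchy--Schwarz inequality,
\[
\sup_{j\le J}|L_{N_j}g|^2\lesssim s^2\sum_{W,W'}\big|[\delta_W]_1K[\delta'_{W'}]_2g\big|^2 .
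\]
Sum over $\Z^2$, and apply Plancherel's theorem first in $W$ and then in $W'$. The result is $\lesssim s^4\norm K^2\norm g_2^2$. By \eqref{K}, this is sufficient.

\medskip
\noindent\textbf{Step IV. Proof of \eqref{goal} for $N\ge10Q$.}
All suprema and variations in this step are over $N\in\LL$ with $N\ge\max(10Q,2^{20Ds})$. Put $g_N=[\Psi_N]_2g$. We first show that
\begin{equation}\label{vg}
\norm{V^\rho(g_N)}_2\lesssim_\rho\norm g_2\qquad(\rho>2).
\end{equation}
Since $\RR_s\subset Q^{-1}\Z$, we have $\Psi_N=\widetilde\Psi_N\Theta$. Here $\Theta$ is the indicator of the set $\{\dist(\xi,\RR_s)<1/(2Q)\}$, and $\widetilde\Psi_N(\xi)=\chi(t)$ with $t=N^{d_2}\dist(\xi,Q^{-1}\Z)$. The function $\widetilde\Psi_N$ differs from $\E_{n\le N^{d_2}/Q}\,e(nQ\xi)$ by $O(\min(t,1/t))$, which is square summable over $\LL$. So \eqref{vg} follows from Plancherel's theorem and Theorem \ref{var}, applied to $[\Theta]_2g$.

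Next we remove $\Phi_N$. Give $\Z_Q=\Z/Q\Z$ its uniform probability measure, and define $\widetilde K:\ell^2(\Z^2)\to L^2(\Z^2\times\Z_Q)$ by
\[
\widetilde Kv(y,r)=\sum_{\alpha\in\RR_s}e(\alpha(r-y_1))\,\big([\chi_\alpha]_1Kv\big)(y).
\]
Orthogonality in $r$ gives $\|\widetilde K\|\le\norm K$. Let $\kappa_N$ be the convolution kernel on $\Z$ of the multiplier $I(N^{d_1}\xi)\chi(10\xi)$. As $\chi(10(\xi-\alpha))=1$ on the support of $\chi_\alpha$, we have
\begin{equation}\label{rep}
L_Ng(x)=\sum_{z\in\Z}\kappa_N(x_1-z)\,\widetilde Kg_N\big((z,x_2),\,x_1\bmod Q\big).
\end{equation}

For a fixed Schwartz function $\varphi$ we have $\kappa_N(z)=\int_0^1\varphi(z+b_1(Nu)^{d_1})du$. The substitution $v=b_1(Nu)^{d_1}$ gives
\[
|\kappa_N(z)|\lesssim N^{-1}(1+|z|)^{1/d_1-1}(1+|z|/N^{d_1})^{-2}.
\]
This majorant is even and decreasing in $|z|$, its sum is $O(1)$, and its maximum is $1/N$. Since $Q\le N$, every translate of $\kappa_N$ by at most $Q$ also has an even decreasing majorant with sum $O(1)$.

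Let $\mathcal M$ be the Hardy--Littlewood maximal operator in the first coordinate of $\Z^2$, and let $Y=\sup_N|\widetilde Kg_N|$. By \eqref{rep},
\[
\sup_N|L_Ng(x)|\lesssim\mathcal MY(x+h\vec e_1,\ x_1\bmod Q)\qquad\text{for every }h\in[Q].
\]
Square this, average over $h\in[Q]$ and sum over $x$. We obtain
\begin{equation}\label{toY}
\Big\|\sup_N|L_Ng|\Big\|_2\lesssim\norm{\mathcal MY}_{L^2(\Z^2\times\Z_Q)}\lesssim\norm Y_{L^2(\Z^2\times\Z_Q)} .
\end{equation}

It remains to estimate $Y$. The kernel of $[\chi_\alpha^2]_1f[\chi_\beta]_2$ at $(y,z)$ is the product of $f(z_1,y_2)$ and two one-dimensional Schwartz kernels at scale $H$. Hence, for every $A>2$, the kernel of $\widetilde K$ is bounded by
\[
C_A2^{4s}H^{-2}(1+|y-z|/H)^{-A}.
\]
Tile $\Z^2$ by squares $B$ of side $H$. For $l\in\Z^2$, the block of $\widetilde K$ that maps $\ell^2(B+Hl)$ into $L^2(B\times\Z_Q)$ has norm at most
\[
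a_l=\min\big(C2^{-cs},\,C_A2^{4s}(1+|l|)^{-A}\big).
\]
Choose $A=30/c$, and take the geometric mean of the two bounds with weights $1-c/10$ and $c/10$. This gives $a_l\lesssim2^{-cs/2}(1+|l|)^{-3}$, so $\sum_la_l\lesssim2^{-cs/2}$.

Apply Lemma \ref{chain} to each block and to the restrictions of $g_N$ to $B+Hl$. By Minkowski's inequality, the $\ell^2(B+Hl)$-valued $\rho$-variation of these restrictions is $\lesssim\norm{V^\rho(g_N)}_{\ell^2(B+Hl)}$. Summing in $\ell^2$ over $B$ and then in $\ell^1$ over $l$ gives
\[
\norm Y_{L^2(\Z^2\times\Z_Q)}\lesssim_\rho H^{\rho/2-1}\,2^{-cs/2}\,\norm{V^\rho(g_N)}_2 .
\]
Define $\rho$ by $15D(\rho/2-1)=c/4$. Then \eqref{vg} and \eqref{toY} yield \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem A}

Write $\mathcal A_Ng$ for the average in \eqref{TA}, and assume $|f|\le1$. Theorem \ref{linear}, applied to $|g|$, shows that for bounded $g$,
\begin{equation}\label{limsup}
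\Big\|\limsup_{N\to\infty}|\mathcal A_Ng|\Big\|_2\le\norm g_2 .
\end{equation}

Suppose first that $g\circ S^q=g$. Then $g\circ S^{P_2(n)}$ depends only on $n$ modulo $q$. On each residue class we have an average of one function, and it converges by Theorem \ref{linear}. By \eqref{limsup}, convergence extends to all bounded $g$ that are measurable with respect to the rational Kronecker factor of $S$.

So we may assume that $g$ is bounded and that its spectral measure for $S$ has no rational atom. Fix $s_0$. Choose $\theta\in C^\infty(\T)$ with $0\le\theta\le1$, vanishing on a neighbourhood $U$ of $\RR_{s_0}$, such that
\[
\norm{g-\theta(S)g}_2\le2^{-s_0}.
\]
Here $\theta(S)$ is given by the spectral theorem, and it is an absolutely convergent series in the powers of $S$. Take $N_0$ from Proposition \ref{max}, and fix $N_1>N_0$. For $x\in X$ and large $M$, apply the proposition to $f_x$ and $[\theta]_2g_x$, where
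\[
f_x(y)=f(T^{y_1}S^{y_2}x),\qquad g_x(y)=g(T^{y_1}S^{y_2}x)1_{[-2M,2M]^2}(y).
\]
As $M\to\infty$, we have $A_N[\theta]_2g_x(y)=\mathcal A_N(\theta(S)g)(T^{y_1}S^{y_2}x)+o(1)$, uniformly for $N\le N_1$ and $y\in[-M,M]^2$. Square the inequality, integrate in $x$ and divide by $M^2$. Letting $M\to\infty$ and then $N_1\to\infty$ gives
\[
\Big\|\sup_{N\in\LL,\ N\ge N_0}|\mathcal A_N(\theta(S)g)|\Big\|_2\lesssim2^{-cs_0/4}\norm g_2 .
\]
Combine this with \eqref{limsup} for $g-\theta(S)g$, and let $s_0\to\infty$. It follows that $\mathcal A_Ng\to0$ almost everywhere along $\LL$. Consequently $\limsup_N|\mathcal A_Ng|\le2(\lambda-1)\norm g_\infty$ almost everywhere. Letting $\lambda\downarrow1$ proves the first assertion.

For the second, take $S=T$, $P_1=P$ and $P_2=Q-P$. If $Q-P$ is constant, use Theorem \ref{linear} instead. \hfill$\square$

\section{Proofs of Theorem B and Theorem C}\label{secBC}

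\subsection{A lemma}

Let $\Av_N$ be the average in the variable $t$ over a discrete or continuous box with side lengths $N\in\N^r$. Limits are taken as $\min_iN_i\to\infty$. For bounded integrands, rounding real side lengths to integers changes the average by $o(1)$, so this covers flows as well.

\begin{lemma}\label{soft}
\begin{enumerate}
\item Let $\pi:Y\to X$ be measure preserving, and let $F_t(y)$ be bounded and jointly measurable. If $\Av_NF_t$ converges almost everywhere on $Y$, then $\Av_N\E(F_t|\pi)$ converges almost everywhere on $X$.
\item Let $\gamma_j(t)$ preserve $\mu$, and assume that $\Av_Nf\circ\gamma_j(t)$ converges almost everywhere for all bounded $f$ and all $j$. Let $\mathcal F\subset L^\infty(\mu)$ span a dense subspace of $L^2(\mu)$. If $\Av_N\prod_jf_j\circ\gamma_j(t)$ converges almost everywhere for all $f_j\in\mathcal F$, then it does so for all $f_j\in L^\infty(\mu)$.
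\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fubini's theorem, $\Av_N$ commutes with $\E(\cdot|\pi)$. Let $O_L$ be the supremum of $|\Av_NF_t-\Av_{N'}F_t|$ over boxes with all sides at least $L$. The corresponding supremum for $\E(F_t|\pi)$ is at most $\E(O_L|\pi)$, and this decreases to $0$.

(2) Replacing $f_1$ by $f_1'$ changes the average by at most
\[
\prod_{j\ge2}\norm{f_j}_\infty\cdot\Av_N|f_1-f_1'|\circ\gamma_1(t).
\]
The last factor converges to a function with integral $\norm{f_1-f_1'}_1$. So, with the other functions fixed, the bounded $f_1$ for which convergence holds form a subspace of $L^\infty(\mu)$ that is relatively closed in the $L^1$ norm. Apply this to $f_1,\ldots,f_k$ in turn.
\end{proof}

\subsection{Proof of Theorem B}

For $\xi\in\HH$ define a function on $(X^k,\mu^k)$ by $\bar\xi=k^{-1/2}\sum_j\xi(x_j)$. The Gaussian families $(\bar\xi)_{\xi\in\HH}$ and $(\xi)_{\xi\in\HH}$ have the same law. Hence there is a measure preserving map $\pi:X^k\to X$ with $\xi\circ\pi=\bar\xi$ for all $\xi\in\HH$.

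Let $\eta_1,\ldots,\eta_k\in\HH$ and $\eta=\sum_j\eta_j$. The Gaussian variable $\sqrt k\sum_j\eta_j(x_j)-\bar\eta$ is orthogonal to every $\bar\xi$, so it is independent of $\pi$. Its variance is
\[
k\sum_j\norm{\eta_j}^2-\norm\eta^2=\sum_{j<l}\norm{\eta_j-\eta_l}^2.
\]
Therefore
\[
\E\Big(\prod_je^{i\sqrt k\,\eta_j(x_j)}\,\Big|\,\pi\Big)=e^{i\eta}\prod_{j<l}e^{-\norm{\eta_j-\eta_l}^2/2}.
\]
Multiply both sides by $\prod_{j<l}\int e^{i(\eta_j+\eta_l)}d\mu=\prod_{j<l}e^{-\norm{\eta_j+\eta_l}^2/2}$. The parallelogram law gives
\begin{equation}\label{id}
\prod_je^{i\eta_j}=e^{(k-1)\sum_j\norm{\eta_j}^2}\;\E\Big(\prod_je^{i\sqrt k\,\eta_j(x_j)}\,\Big|\,\pi\Big)\prod_{j<l}\int e^{i(\eta_j+\eta_l)}d\mu .
\end{equation}

Now fix $\xi_1,\ldots,\xi_k\in\HH$, and take $\eta_j=\xi_j\circ\gamma_j$ with Gaussian transformations $\gamma_j$. The first factor on the right of \eqref{id} is then a constant $C$ that does not depend on the $\gamma_j$. Also
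\[
\int e^{i(\eta_j+\eta_l)}d\mu=\int e^{i\xi_j(y)}\,e^{i\xi_l(\gamma_l\gamma_j^{-1}y)}\,d\mu(y).
\]
Let $Y=X^k\times X^{\binom k2}$, with product measure and with coordinates $x_j$ and $y_{jl}$, $j<l$. Extend $\pi$ to $Y$ by ignoring the $y_{jl}$. Define
\[
F=\prod_je^{i\sqrt k\,\xi_j(x_j)}\prod_{j<l}e^{i\xi_l(y_{jl})},\qquad F'=C\prod_{j<l}e^{i\xi_j(y_{jl})},
\]
and let $\widehat\gamma$ act on $Y$ by $x_j\mapsto\gamma_jx_j$ and $y_{jl}\mapsto\gamma_l\gamma_j^{-1}y_{jl}$. Then \eqref{id} reads
\begin{equation}\label{lin}
\prod_{j=1}^ke^{i\xi_j}\circ\gamma_j=\E\big(F'\cdot F\circ\widehat\gamma\;\big|\;\pi\big).
\end{equation}
The functions $F$ and $F'$ are bounded, and they do not depend on the $\gamma_j$.

In case (1), let $\Gamma=\langle T_1,\ldots,T_d\rangle$. The nilpotent group $\Gamma^{k+\binom k2}$ acts coordinatewise on $Y$, and $\widehat\gamma(n)$ is a product of polynomial powers of its elements. By Theorem \ref{linear}(1), the averages $\Av_NF\circ\widehat\gamma(n)$ converge almost everywhere on $Y$. In cases (2) and (3) the same follows from Theorem \ref{linear}(2) and (3).

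By \eqref{lin} and Lemma \ref{soft}(1), the multiple averages converge almost everywhere when $f_j=e^{i\xi_j}$. Lemma \ref{soft}(2) extends this to all bounded $f_j$. \hfill$\square$

\subsection{Proof of Theorem C}

We may remove the factors with constant $P_j$, and merge two factors whose polynomials differ by a constant. So assume that all $P_j$ and all $P_j-P_l$, $j\ne l$, are non-constant. By Theorem \ref{linear} we may assume $k\ge2$. The conclusion passes to factors. Hence we may take $T=T_1\times T_2$, where $T_1$ is Gaussian and $T_2$ is the weakly mixing Poisson suspension of $(Z,m,R)$.

For a simple function $v:Z\to[-1,0]$ with support of finite measure, put
\[
p_v(\omega)=\prod_{z\in\omega}(1+v(z))\in[0,1],
\]
where points are counted with multiplicity. Then $p_v\circ T_2^n=p_{v\circ R^n}$.

The functions $p_v$ with $v\ge-1/k$ span a dense subspace of $L^2$. Indeed, they include $\prod_at_a^{\omega(B_a)}$ for disjoint sets $B_a$ of finite measure and $t_a\in[1-1/k,1]$. By uniqueness of power series, a function orthogonal to all of these is orthogonal to every event $\bigcap_a\{\omega(B_a)=n_a\}$.

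By Lemma \ref{soft}(2), it therefore suffices to treat $f_j=e^{i\xi_j}\otimes p_{v_j}$ with $-1/k\le v_j\le0$. Let $B$ be a set of finite measure containing the supports of all the $v_j$. Put
\[
v_{j,n}=v_j\circ R^{P_j(n)},\qquad B_{j,n}=R^{-P_j(n)}B,\qquad q_n=p_{v_{1,n}+\cdots+v_{k,n}}.
\]

\medskip
\noindent\textbf{Step I. Convergence with $q_n$ in place of $\prod_jp_{v_{j,n}}$.}
Let $\omega_1,\ldots,\omega_k$ be independent Poisson processes of intensity $m/k$, and let $\pi'(\omega_1,\ldots,\omega_k)=\sum_j\omega_j$. By the colouring theorem,
\[
\E\Big(\prod_jp_{kv_{j,n}}(\omega_j)\,\Big|\,\pi'\Big)(\omega)=\prod_{z\in\omega}\frac1k\sum_j\big(1+kv_{j,n}(z)\big)=q_n(\omega).
\]
The function under the conditional expectation is the fixed function $\bigotimes_jp_{kv_j}$, composed with $R_*^{P_1(n)}\times\cdots\times R_*^{P_k(n)}$. Take the tensor product of this identity with \eqref{lin}. Theorem \ref{linear}(1) and Lemma \ref{soft}(1) then show that
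\begin{equation}\label{qn}
\E_{n\in[N]}\,q_n(\omega)\prod_je^{i\xi_j(T_1^{P_j(n)}x)}
\end{equation}
converges for almost every $(x,\omega)$. This step is valid for any number of arbitrary polynomials.

\medskip
\noindent\textbf{Step II. Collisions have density zero.}
Fix $j\ne l$. Call $n$ a \emph{collision time} for $\omega$ if $\omega(B_{j,n}\cap B_{l,n})\ge1$. Let $w_{j,n}=-\frac121_{B_{j,n}}$ and
\[
\Delta_n=p_{w_{j,n}}p_{w_{l,n}}-p_{w_{j,n}+w_{l,n}} .
\]
Then $\Delta_n(\omega)=2^{-\omega(B_{j,n})-\omega(B_{l,n})}$ at collision times, and $\Delta_n(\omega)=0$ at all other times.

By hypothesis, $P_j$ and $P_l$ are both linear, or have different degrees, or have the same leading term. So the averages of $p_{w_{j,n}}p_{w_{l,n}}$ converge almost everywhere, by Theorem \ref{double} or Theorem A. The averages of $p_{w_{j,n}+w_{l,n}}$ converge almost everywhere by Step I with two polynomials. Hence $\E_{n\in[N]}\Delta_n$ converges almost everywhere.

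Its integral is at most $\E_{n\in[N]}m(B\cap R^{P_j(n)-P_l(n)}B)$. Now $m(B\cap R^{-h}B)$ is the covariance of $\omega(B)$ and $(T_2^h\omega)(B)$. Since $T_2$ is weakly mixing, these averages tend to $0$, by the case of one function in Theorem \ref{PET}, which extends to $L^2$ by density. As $\Delta_n\ge0$, we conclude that $\E_{n\in[N]}\Delta_n\to0$ almost everywhere.

For every $M$, the indicator of a collision at time $n$ is at most
\[
4^M\Delta_n+1_{\{\omega(B_{j,n})>M\}}+1_{\{\omega(B_{l,n})>M\}} .
\]
By Theorem \ref{linear}, the upper density of the collision times therefore has expectation at most $2\,\mathbb P(\omega(B)>M)$. Letting $M\to\infty$ shows that this density is zero almost surely.

If $n$ is not a collision time for any pair $j\neq l$, then $\prod_jp_{v_{j,n}}(\omega)=q_n(\omega)$. So the average in Theorem C differs from \eqref{qn} by a quantity that tends to $0$ almost everywhere. \hfill$\square$

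\section{Proofs of Theorem D and Corollary E}\label{secDE}

\subsection{Proof of Theorem D}

By uniform approximation we may assume that $g$ and the $f_i$ take finitely many values. The polynomials $P(n+h)$, $h\in\Z$, have the same leading term. Their pairwise differences are non-constant, because $\deg P\ge2$. By Theorems C and \ref{PET}, for almost every $x$ the sequence $(g(S^{P(n)}x))_n$ is generic for an independent identically distributed process, whose marginal is the law of $g$.

Almost every ergodic component of $T^{a_i}$ has zero entropy. By Birkhoff's theorem, for almost every $x$ each sequence $(f_i(T^{a_in}x))_n$ is therefore generic for a process of zero entropy.

Fix $x$ with all these properties, and consider any limit point of the joint empirical measures of the $l+1$ sequences. It is a joining of a Bernoulli process with a joining of $l$ processes of zero entropy. The latter joining has zero entropy, so it is disjoint from the Bernoulli process \cite{F}. Hence every limit point of the average in Theorem D equals $0$. The last assertion follows from Theorem \ref{double}, or from Birkhoff's theorem if $a_1a_2=0$. \hfill$\square$

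\subsection{Proof of Corollary E}

We first identify the limit in Theorem B(3). We claim that for bounded $h_j$,
\begin{equation}\label{prod}
\frac1M\int_0^M\prod_jh_j(S^{Q_j(t)}x)\,dt\longrightarrow\prod_j\int h_j\,d\mu\qquad\text{almost everywhere.}
\end{equation}
It suffices to prove this in $L^2(\mu)$ for $h_j=e^{i\xi_j}$. Put $\eta_j(t)=\xi_j\circ S^{Q_j(t)}$. For $j\ne l$, the inner product $\langle\eta_j(t),\eta_l(t)\rangle$ has the form $\widehat\tau(Q(t))$, with $\tau$ a non-atomic complex measure and $Q$ a non-constant polynomial. For all $j,l$, the inner product $\langle\eta_j(t),\eta_l(t')\rangle$ has the form $\widehat\tau(Q(t)-a)$, with $a$ depending on $t'$. Uniformly in $a$,
\[
\frac1M\int_0^M|\widehat\tau(Q(t)-a)|^2dt\le\iint\Big|\frac1M\int_0^Me((\theta-\theta')Q(t))dt\Big|\,d|\tau|(\theta)\,d|\tau|(\theta')\longrightarrow0 .
\]
Using $\int e^{i\eta}d\mu=e^{-\norm\eta^2/2}$, we see that the mean of the left side of \eqref{prod} tends to the right side and that its variance tends to $0$. This proves \eqref{prod}.

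A bounded function $f$ is an $L^1$ limit of the functions $\frac1\delta\int_0^\delta f\circ T^u\,du$. As in Lemma \ref{soft}(2), we may therefore assume that each $f_i$ and each $g_j$ is uniformly Lipschitz along the orbits of its flow.

Let $J$ be the set of those $j$ for which $Q_j$ has the largest degree $d$, and let $b_j$ be the leading coefficient of $Q_j$. Let $w(t)$ be the product of all the factors $f_i(T^{P_i(t)}x)$ and all the factors $g_j(S^{Q_j(t)}x)$ with $j\notin J$. By induction on the number of degrees, it suffices to show that
\begin{equation}\label{top}
\frac1M\int_0^Mw(t)\Big(\prod_{j\in J}g_j(S^{Q_j(t)}x)-\prod_{j\in J}\int g_j\,d\mu\Big)dt\longrightarrow0 .
\end{equation}

Fix $h\in\N$. As $t\to\infty$, the substitution $t\mapsto t+h/(dt^{d-1})$ has derivative $1+o(1)$. It changes $w(t)$ by $o(1)$, and it changes $Q_j(t)$ by $b_jh+o(1)$ for $j\in J$. So we may replace each $g_j$, $j\in J$, by $g_j\circ S^{b_jh}$ in \eqref{top}, at a cost of $o(1)$.

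Average over $h\in[H]$, and use the Cauchy--Schwarz inequality and \eqref{prod}. Almost everywhere, the upper limit of the modulus of the left side of \eqref{top} is at most
\[
\norm w_\infty\Big\|\E_{h\in[H]}\bigotimes_{j\in J}g_j\circ S^{b_jh}-\prod_{j\in J}\int g_j\,d\mu\Big\|_{L^2(\mu^J)} .
\]
The product of the weakly mixing transformations $S^{b_j}$ is ergodic, so this tends to $0$ as $H\to\infty$. \hfill$\square$

\section{A question}\label{secQ}

In the proof of Theorem C, the hypothesis on leading coefficients was used only to obtain convergence for two functions. A positive answer to the following question would therefore give Theorem C for all integer polynomials.

\begin{ques}
Let $P,Q\in\Z[n]$ have the same degree $\ge2$ and different leading coefficients, for instance $P(n)=n^2$ and $Q(n)=2n^2+n$. Does $\E_{n\in[N]}f(T^{P(n)}x)g(T^{Q(n)}x)$ converge almost everywhere for every such pair, in every system and for all bounded $f,g$?
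\end{ques}

For such a pair, no transpose of the average has distinct degrees, so the argument of Section \ref{secA} does not apply.

\end{document}
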